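\documentclass{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{statement}[theorem]{Statement}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cc}{\mathcal C}
\newcommand{\ce}{\mathcal E}
\newcommand{\cb}{\mathcal B}
\newcommand{\ca}{\mathcal A}
\newcommand{\cm}{\mathcal M}
\newcommand{\cu}{\mathcal U}
\newcommand{\fb}{\mathfrak B}
\newcommand{\ft}{\mathfrak T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\un}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\bx}{\boxtimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
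\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\fp}{FPdim}

\title{Weakly integral fusion categories are weakly group-theoretical}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{18M20; 16T05; 14D07; 20F36}

\begin{document}
\begin{abstract}
We prove that every complex fusion category of integer Frobenius--Perron dimension is weakly group-theoretical. This answers a question of Etingof, Nikshych and Ostrik, and applies to the representation category of every semisimple quasi-Hopf algebra. In particular, every simple integral modular fusion category is pointed. The proof studies the braid group representations of a minimal counterexample. Hodge theory shows that they are unitary, and harmonic maps to buildings show that they are integral. Their characters then have moments that no sequence of finite groups can have. As an application, the least dimension of a non-trivial perfect integral modular fusion category is $3600$.
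\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Burnside's $p^aq^b$-theorem was extended to fusion categories by Etingof, Nikshych and Ostrik \cite{ENO2}. They called a fusion category \emph{weakly group-theoretical} if it is Morita equivalent to a nilpotent one. Such a category is built from finite groups and cohomological data, and it is \emph{weakly integral}: its Frobenius--Perron dimension is an integer. They asked whether the converse holds \cite[Question 2]{ENO2}.

This question motivates the study of perfect modular categories by Burciu and Palcoux \cite{BP}. They record two of its special cases as open, and these are equivalent by \cite{LPR}.
\begin{statement}\label{st1} Simple integral fusion categories are weakly group-theoretical. \end{statement}
\begin{statement}\label{st2} Simple integral modular fusion categories are pointed. \end{statement}
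Positive answers are known under restrictions on the dimension \cite{ENO2,Yu,BD}, on the rank \cite{ABPP}, or on the class dimensions \cite{Bu}. The question is also the obstacle to the open direction of the property F conjecture, see \cite{ABCPT,LR}. The goal of this paper is to answer it in general.

\subsection{Main results of the paper}
\begin{theorem}\label{main}
Every weakly integral fusion category over $\C$ is weakly group-theoretical.
\end{theorem}
\begin{corollary}\label{cor:simple}
Statements \ref{st1} and \ref{st2} hold. A non-pointed simple integral fusion category is equivalent to $\Rep(G)$ for a non-abelian finite simple group $G$.
\end{corollary}
The next corollary settles the dimension part of the two questions on perfect categories and Hopf algebras in \cite{BP}.
\begin{corollary}\label{cor:perfect}
The dimension of a non-trivial perfect integral modular fusion category is divisible by $|G|^2$ for a non-abelian finite simple group $G$. So it is even and at least $3600$.
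\end{corollary}
\begin{corollary}\label{cor:more}
A weakly integral fusion category is unitarizable and has the strong Frobenius property. If it is braided, its braid group representations have finite image.
\end{corollary}

Theorem \ref{main} is proved by excluding the following objects.
\begin{defn}
An integral braided fusion category $\ce$ is \emph{critical} if it is not pointed, its proper fusion subcategories are pointed, and its pointed part is equal to its M\"uger center and is $\mathrm{Vec}$ or $\mathrm{sVec}$.
\end{defn}
For even $n$, put $V_n=\Hom(\un,\bigotimes_{X\in\Irr(\ce)}X^{\ot n})\neq0$. Let $\mathsf B_n$ be the group of braids that preserve the colouring of the strands by $\Irr(\ce)$. It acts on $V_n$. We prove three results about a critical category, which together are contradictory.
\begin{theorem}\label{moments}
There is a constant $c$ with the following property. Given $k,l\ge0$, for large $n$ the space of $\mathsf B_n$-invariant linear forms on $V_n^{\ot k}\ot\overline V_n^{\ot l}$ is zero if $k\ne l$, and has dimension at most $k!\,c^k$ if $k=l$.
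\end{theorem}
\begin{theorem}\label{unitary}
The braid group representations of a critical category are unitarizable.
\end{theorem}
\begin{theorem}\label{integral}
Their traces are algebraic integers.
\end{theorem}

\subsection{Sources of the method}
Two substantial results are quoted: Godfard's Hodge structures on conformal blocks (Theorem \ref{godfard}), and the theory of pluriharmonic maps to buildings (Theorem \ref{harmonic}). The classification of finite simple groups is not used.

Several steps have models elsewhere. Proposition \ref{hilbert} is an analogue of the nilpotency theorems of Bergman--Isaacs and Bahturin--Linchenko \cite{BI,BL}, and its polynomial identity comes from a dimension count in the manner of Regev. The algebra in \S\ref{sub:R} is modelled on the ring of components of Hurwitz spaces \cite{EVW}. Proposition \ref{points} is a Goursat-type argument, as in \cite{DNO}. A Gaussian law for quantum invariants of random $3$-manifolds appears in \cite{DW}. Theorem \ref{integral} parallels the integrality of rigid local systems \cite{EG}, with a different proof. The use of the top Hodge degree was suggested by Lusztig's $a$-function, and the parity argument by K.~Saito's treatment of the weights of an isolated singularity \cite{Sa}.

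The paper is organized as follows. In \S\ref{sec:crit} Theorem \ref{main} is reduced to critical categories. Theorem \ref{moments} is proven in \S\ref{sec:inv}. In \S\ref{sec:hodge} the Hodge grading is normalized and shown to be integer-valued. In \S\ref{sec:op} we extract commuting operators from its expansion at a node. In \S\ref{sec:term} we find a common kernel for them and prove Theorem \ref{unitary}. Theorems \ref{integral} and \ref{main} are proven in \S\ref{sec:int}, and the corollaries in \S\ref{sec:app}.

All categories are over $\C$. A weakly integral category carries the spherical structure with $d_X=\fp(X)$. A bar denotes complex conjugation. General facts on fusion categories are taken from \cite{EGNO}.

\section{Critical categories}\label{sec:crit}
\begin{proposition}\label{reduction}
Let $\cc$ be a weakly integral non-degenerate braided fusion category with no non-trivial Tannakian subcategory. Then $\cc$ is nilpotent or contains a critical subcategory. If no critical category exists, Theorem \ref{main} holds.
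\end{proposition}
\begin{proof}
Every symmetric subcategory of $\cc$ is $\mathrm{Vec}$ or $\mathrm{sVec}$. The category $\cc_{ad}=(\cc_{pt})'$ is integral, and it centralizes all invertible objects. If it is pointed, $\cc$ is nilpotent. Otherwise let $\ce\subseteq\cc_{ad}$ be a minimal non-pointed fusion subcategory. Its invertible objects are transparent, and its M\"uger center is symmetric. So $\ce$ is critical.

Weakly group-theoretical categories are closed under extensions, equivariantizations and quotients \cite[Proposition 4.1]{ENO2}. So if Theorem \ref{main} fails, it fails for a Drinfeld center. Take a non-degenerate braided counterexample $\cc$ of least dimension. If $\Rep(G)\subseteq\cc$ is Tannakian, then $\cc$ is an equivariantization of a $G$-extension of a non-degenerate category of dimension $\fp(\cc)/|G|^2$ \cite[\S4.4]{DGNO}. Hence $G=1$, and the first assertion applies.
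\end{proof}

From now on $\ce$ is critical. Its reverse and its Galois conjugates are critical too. We write $f$ for its fermion, if there is one. A connected \'etale algebra in a weakly integral braided category has trivial twist \cite[Lemma 2.2.4]{Sc}.
\begin{lemma}\label{basic}
\begin{enumerate}
\item For simple $X$, the only invertible summand of $X\ot X^*$ is $\un$. If $X$ is not invertible, then $X\ot X^*$ generates $\ce$.
\item Some simple $X$ has $\theta_X^4\ne1$.
\item If $A\neq\un$ is a connected \'etale algebra in $\ce$, then for some simple $X$ the module $X\ot A$ has no non-zero local summand.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $\theta_{fX}=-\theta_X$, so $fX\not\simeq X$. If $d_X>1$, then $X\ot X^*$ therefore has a non-invertible summand.

(2) Suppose $\theta^4=1$. Let $\cm=\ce$ if $\ce$ is non-degenerate, and otherwise let $\cm$ be a minimal non-degenerate extension \cite{JFR}. We claim that the twist of $\cm$ has $2$-power order.

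Only the second case needs proof. A linear lift of the modular representation of $\cm$ factors through some $SL_2(\Z/n)=G_2\times G_{\rm odd}$ \cite{DLN}. The span $W$ of the vectors $X+fX$, $X\in\Irr(\ce)$, is stable under $S$ and $T^2$. So it is stable under $\Gamma(2)$, and hence under $G_{\rm odd}$. The odd part of $T$ is scalar on $W$, and its normal closure is $G_{\rm odd}$. So $G_{\rm odd}$ acts by one character on $W$ and on all its translates. The vector $ST(\un+f)$ is proportional to $S(\un-f)$, which involves every simple object outside $\ce$. This proves the claim.

By the Cauchy theorem \cite{BNRW}, $\dim\cm$ is a power of $2$. So $\ce$ is nilpotent \cite[Theorem 8.28]{ENO1}, contrary to (1).

(3) Encircling an $A$-module by an $A$-loop, divided by $d_A$, is the projection onto its local part \cite[Lemma 4.3]{KO}. On $X\ot A$, the Frobenius relations reduce the trace of this projection to the Hopf link value $S_{X,A}$. So $\chi_X:=S_{X,A}/d_X$ is a non-negative rational number. It is also an algebraic integer.

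The sum $\sum_Xd_XS_{X,a}$ equals $d_a\dim\ce$ for transparent $a$, and vanishes for the other simple $a$. Since $f\not\subset A$, we get $\sum_Xd_X^2\chi_X=\sum_Xd_X^2$. As $\chi_{\un}=d_A>1$, some $\chi_X$ is zero.
\end{proof}

\section{Commutative algebras and braid invariants}\label{sec:inv}
\subsection{Finite generation}
Let $\cb$ be an integral braided fusion category, and let $G$ be the sum of its simple objects. Let $R$ be a commutative algebra in $\mathrm{Ind}(\cb)$. We call $R$ \emph{finite} if it lies in $\cb$. Put $R^0=\Hom(\un,R)$ and $E(R)=\End_R(G\ot R)$. Modules over $E(R)$ correspond to $R$-modules.
\begin{lemma}\label{finite}
Let $R$ be finite. An ideal $I$ with $\Hom(\un,I)=0$ is nilpotent. If $R$ is simple and $R^0=\C$, then $R$ is \'etale.
\end{lemma}
\begin{proof}
The partial trace over $G$ gives a map $\tau:E(R)\to R^0$. The trace of $\varphi$ on $G\ot R$ is the trace of multiplication by $\tau(\varphi)$ on $R$. A non-zero idempotent has positive trace. So the ideal $\Hom(G,G\ot I)$ of $E(R)$ contains none and is nilpotent. Hence $I$ is nilpotent.

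If $R$ is simple, the pairing $R\ot R\to R\to\un$ is non-degenerate, because its radical is an ideal. So the form $\tau(\varphi\psi)$ is non-degenerate on $E(R)$. When $R^0=\C$, the map $\tau$ kills nilpotent elements. Thus $E(R)$ is semisimple, and $R$ is \'etale by \cite[Proposition 2.7]{DMNO}.
\end{proof}
\begin{proposition}\label{hilbert}
Let $R=\un\oplus R_+$ be graded and generated by an object $R_1\in\cb$. If $R^0=\C$, then $R$ is finite. In general $R^0$ is finitely generated, and $R$ is a finitely generated $R^0$-module.
\end{proposition}
\begin{proof}
The graded algebra $E=E(R)$ is generated in degrees at most $1$. It is the convolution algebra $\Hom(H,R)$ of the coalgebra $H=G^*\ot G$. Since $R$ is commutative, for $w\in S_n$ we have
\[
\varphi_{w(1)}\cdots\varphi_{w(n)}=\mu_n\circ(\varphi_1\ot\dots\ot\varphi_n)\circ\beta_w\circ\Delta_n ,
\]
where $\beta_w$ is a braid that depends only on $w$. The $n!$ morphisms $\beta_w\Delta_n$ lie in $\Hom(H,H^{\ot n})$, whose dimension grows exponentially. So they are linearly dependent for large $n$, and $E$ satisfies a polynomial identity. Therefore its simple modules are finite-dimensional and its Jacobson radical is nilpotent \cite[\S6.3]{Ro}.

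Suppose $R^0=\C$. A simple $E$-module is an $R$-module in $\cb$, so $R$ acts on it through a finite quotient. The image of $R_+$ in this quotient is nilpotent by Lemma \ref{finite}. So $E_+$ lies in the radical, and $R$ is finite.

In general, apply this to $R/R\,R^0_+$. It follows that $R$ is a finitely generated $R^0$-module, and that finitely many invariants generate the ideal $R\,R^0_+$. By semisimplicity of $\cb$ they generate the ideal $R^0_+$ of $R^0$, and hence the algebra $R^0$.
\end{proof}

\subsection{The algebra of coinvariants}\label{sub:R}
Fix $(k,l)\ne(0,0)$. Put
\[
\cb=\ce^{\bx k}\bx\overline\ce^{\bx l},\qquad Y_X=X^{\bx k}\bx\overline X^{\bx l},\qquad Y=\bigoplus_{X\in\Irr(\ce)}Y_X .
\]
Let $R=\bigoplus_n(Y^{\ot n})_{B_n}$ be the algebra of braid coinvariants. It is commutative. It is graded by $\Z^r$, where $r=|\Irr(\ce)|$, according to the number of strands of each colour. The dual of $R^0_{(n,\dots,n)}$ is the space in Theorem \ref{moments}.

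Let $\fm\subset R^0$ be a maximal ideal. The algebra $R/\fm R$ is finite, with invariants $\C$. By Lemma \ref{finite} it has a unique simple quotient $A_\fm$, which is connected and \'etale. Call $\fm$ \emph{full} if every $Y_X$ has non-zero image in $A_\fm$. Apply Proposition \ref{hilbert} to the subalgebra generated by $Y_X$. It shows that this image is non-zero if and only if some invariant of positive degree, involving only the colour $X$, lies outside $\fm$.

Let $\phi:\ce\to\overline\ce$ be a braiding-reversing equivalence with $\phi(X)\simeq\overline X^*$ for all $X$. It defines an \'etale algebra $A_\phi=\bigoplus_XX\bx\overline X$. Up to isomorphism there are finitely many such $\phi$ \cite[Theorem 2.31]{ENO1}. Let $c$ be their number.
\begin{proposition}\label{points}
If $\fm$ is full, then $k=l$. Moreover $A_\fm$ is a tensor product of algebras $A_\phi$, along a bijection between the factors $\ce$ and the factors $\overline\ce$.
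\end{proposition}
\begin{proof}
Write $A=A_\fm$, and let $\ce_i$ be the factors of $\cb$. Write $X_i$ for the $i$-th factor of $Y_X$. Let $\Phi:\cb\to\cb_A$ be the free module functor.

The algebra $A$ is a local module over $A\cap\ce_i$, and it contains every $Y_X$. By Lemma \ref{basic}(3), $A\cap\ce_i=\un$. So $\Phi$ identifies $\ce_i$ with a fusion subcategory $\ca_i\subseteq\cb_A$.

Choose a maximal set $S$ of factors such that $A\cap\cb_S$ is a sum of invertible objects, where $\cb_S=\bx_{j\in S}\ce_j$. Then $\Phi$ takes simple objects of $\cb_S$ to simple objects. For $i\notin S$, the algebra $A$ contains a non-invertible simple object $U\bx Z$ with $U\in\cb_S$ and $Z\in\ce_i$. Thus $\Phi(U)\simeq\Phi(Z)^*$, and $U$ is not invertible. By Lemma \ref{basic}(1), $U\ot U^*$ generates a category containing some $\ce_j$ with $j\in S$. Hence $\ca_j\subseteq\ca_i$, and equality holds by dimension.

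The resulting equivalence $\phi:\ce_i\to\ce_j$ reverses the braiding, because the two factors centralize each other. Three factors cannot have the same image, since $\ce$ is not symmetric. Every $j\in S$ occurs: otherwise, for non-invertible $X$, every simple summand of $\Phi(Y_X)$ would be non-invertible, whereas $Y_X\subset A$. So the factors are matched in pairs $(i,j)$.

Since $\Phi(Y_X)$ contains the unit, each $\phi(X_i)\ot X_j$ contains an invertible object. So $\phi(X_i)^*$ is $X_j$ or $fX_j$, and $\theta_{X_i}\theta_{X_j}=\pm1$ accordingly. By Lemma \ref{basic}(2), one factor of each pair is $\ce$ and the other is $\overline\ce$. Then $\theta_{X_i}\theta_{X_j}=1$, so $\phi(X_i)^*\simeq X_j$ and $A\cap(\ce_i\bx\ce_j)=A_\phi$.

The tensor product of these algebras is simple, so it embeds in $A$. By Lemma \ref{basic}(1), $Y_X$ has multiplicity one in $A$. So the tensor product contains the generators of $A$, and equals $A$.
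\end{proof}
\begin{lemma}\label{smooth}
At a full ideal $\fm$, the ring $R^0$ is regular.
\end{lemma}
\begin{proof}
Let $J$ be the kernel of $R\to A=A_\fm$. As $A$ is separable, the finite algebra $R/J^2$ splits as $A\oplus J/J^2$. So the $A$-module $J/J^2$ is a quotient of $Y\ot A$. It is local because $R$ is commutative.

By Proposition \ref{points}, $\cb_A\simeq\cb_S$, and the local simple modules are the invertible ones. By Lemma \ref{basic}(1), the local part of $Y_X\ot A$ is one copy of $A$. So $J/J^2$ is generated by $r$ invariants. The ideal $J$ is nilpotent modulo $\fm R$. By Nakayama's lemma these invariants generate $J$ locally at $\fm$, and so they generate $\fm$ locally.

On the other hand, the orbit of $\fm$ under the grading torus has dimension $r$, because each colour has a non-vanishing invariant. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{moments}}
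The algebra $S=\bigoplus_nR^0_{(n,\dots,n)}$ is finitely generated. Its elements of positive degree vanish at every ideal that is not full. By Lemma \ref{smooth}, $S[1/s]$ is reduced for each homogeneous $s\in S_+$. So the nilradical of $S$ vanishes in large degrees.

Hence, for large $n$, the dual of $R^0_{(n,\dots,n)}$ is spanned by evaluations at full ideals, one for each torus orbit. Since $Y_X$ has multiplicity one in $A_\fm$, the algebra $A_\fm$ determines the orbit. Proposition \ref{points} gives no orbit if $k\neq l$, and at most $k!\,c^k$ orbits if $k=l$. \qed

\medskip
For $k=l=1$, the evaluations factor through the multiplication of some $A_\phi$. This gives:
\begin{corollary}\label{diagonal}
Let $n$ be large, and let $h$ be a $\mathsf B_n$-invariant sesquilinear form on $V_n$. Decompose $V_n$ according to the simple object to which a given set of adjacent strands fuses. Then the summands are $h$-orthogonal. If $h\neq0$, then $c\ge1$.
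\end{corollary}

\section{The Hodge grading}\label{sec:hodge}
\subsection{Conformal blocks}
For simple objects $a_i$, called \emph{labels}, the space $V(a_1,\dots,a_n)=\Hom(\un,a_1\ot\dots\ot a_n)$ defines a local system on the moduli space of $n$-pointed spheres with tangent vectors. Fix $N$ with $\theta^N=1$. The local system extends to a smooth proper Deligne--Mumford stack $\cm_n$. This stack is obtained from $\overline M_{0,n}$ by taking $N$-th roots of the boundary divisors and of the cotangent lines. On a boundary divisor we have the gluing isomorphism
\begin{equation}\label{gluing}
V=\bigoplus_bV(\dots,b)\ot V(b^*,\dots).
\end{equation}

A \emph{Hodge grading} is a smooth grading $V=\bigoplus V^p$ that makes $V$ a polarizable complex variation of Hodge structure. In particular the filtration $F^p=\bigoplus_{q\ge p}V^q$ is holomorphic, and $\nabla F^p\subseteq F^{p-1}\ot\Omega^1$. A \emph{polarization} is a flat Hermitian form for which the $V^p$ are orthogonal and definite of sign $(-1)^p$. We identify a grading with its grading operator.
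\begin{theorem}[Godfard \cite{Go1,Go2}]\label{godfard}
For any ribbon fusion category, the local systems $V$ are semisimple and have integer Hodge gradings $P$. These are compatible with permutations and with insertion of the label $\un$. On the summand $b$ of \eqref{gluing} we have $P=P_1+P_2-q_b$, where $q_b$ is the degree of the line $V(b,b^*)$.
\end{theorem}
We do not assume that polarizations are compatible with gluing.

\subsection{Normalization and parity}
We write $\bar x$ for the complex conjugate of a pointed curve $x$.
\begin{proposition}\label{parity}
The critical category $\ce$ has a system of integer Hodge gradings $p$, compatible with permutations and with insertion of $\un$, such that:
\begin{enumerate}
\item $p=p_1+p_2$ on \eqref{gluing};
\item there are flat antilinear isomorphisms $\rho:V(x;a_1,\dots,a_n)\to V(\bar x;a_1^*,\dots,a_n^*)$ that preserve $p$ and respect each summand of \eqref{gluing} up to a scalar.
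\end{enumerate}
The corresponding system for $\ce^{rev}$ is $-p$.
\end{proposition}
\begin{proof}
\emph{Uniqueness.} Two Hodge gradings of a local system differ only by constant gradings on the multiplicity spaces of its simple constituents \cite{De}. So their difference is flat. For two systems with the same gluing rule, the difference is additive under gluing. It is therefore a Davydov--Yetter $2$-cocycle, and a coboundary by \cite[Theorem 2.27]{ENO1}. So it is a scalar on each $V(a_1,\dots,a_n)$.

\emph{Normalization.} Composition identifies $V(x;a_i)$ with the dual of $V(\bar x;a_i^*)$. The transpose of $P$ is thus a second system $P'$ with the same gluing rule. Put $p=\frac12(P+P'-\sum q_{a_i})$. It differs from $P$ by scalars in $\frac12\Z$ and satisfies (1). The dual spaces $V(a,b,c)$ and $V(a^*,b^*,c^*)$ have transposed gradings. By uniqueness, (1) and this symmetry of the degrees determine $p$. This gives the last assertion.

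\emph{Symmetry.} Averaging a polarization of $V_n$ over permutations makes it $\mathsf B_n$-invariant. By Corollary \ref{diagonal}, an equivalence $\phi$ exists. It induces flat antilinear isomorphisms $\rho$. They transport $p$ to a system with the same two properties, so they preserve $p$.

\emph{Parity.} Fix $a,b$. For large even $n$, the space
\[
W=V(a,b,b^*,a^*)=\End(a\ot b)=\bigoplus_c\End(\Hom(c,a\ot b))
\]
is a tensor factor of a summand of $V_n$ on a boundary divisor. Restrict the invariant polarization to $W\ot\xi$, with $\xi$ homogeneous. After a change of sign we get a flat form $h$ on $W$ that has sign $(-1)^p$. By Corollary \ref{diagonal}, the summands of \eqref{gluing} are $h$-orthogonal at each boundary point of $\cm_4$.

Let $\Omega\in W$ be the identity, and let $\Omega_c$ be its component in the summand $c$. At the boundary point where $a$ meets $a^*$, the vector $\Omega$ spans the summand labelled $\un$ and has degree $0$. So $h(\Omega,\Omega)>0$. The orthogonal projection onto this summand is the normalized trace. Therefore
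\[
h(\Omega_c,\Omega_c)=h(\Omega_c,\Omega)=\frac{N_{ab}^c\,d_c}{d_ad_b}\,h(\Omega,\Omega)>0\qquad\text{if }N_{ab}^c\ne0 .
\]
At the boundary point where $a$ meets $b$, the grading acts on the summand $c$ by $y\mapsto py+yp$. So the components of $\Omega_c$ have degrees $2p_i$, where the $p_i$ are the degrees of $\Hom(c,a\ot b)$. These integers all have the same parity, and the inequality shows that they are even. Thus $p$ is integer-valued on three-point spaces, and by (1) everywhere.
\end{proof}

\section{Operators at a node}\label{sec:op}
Let $\alpha$ be the largest degree that occurs in a three-point space. In this section and the next we assume $\alpha>0$, and we seek a contradiction.

\subsection{Depth and cross-terms}
On $\cm_n$, $n\geq3$, define the \emph{depth} as $\alpha(n-2)-p$. It is a non-negative integer, and it is additive under gluing. From now on $V(x)$ denotes the sum over all labels. Its depth $0$ part $T(x)$ is a step of the Hodge filtration. Its depth $1$ part is denoted $D(x)$. Gluing a three-point space of degree $\alpha$ alternately to its dual shows that $T\neq0$ for all $n$. Everything below is graded by the labels, and vectors and linear forms may be taken homogeneous.

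A \emph{splitting} at $x$ is a decomposition of $V(x)$ by depth that induces the Hodge filtration. Trivialize $V$ near $x$ by the flat connection. There is a unique holomorphic operator $g(y)$, equal to $1$ plus terms that increase depth, with $F(y)=g(y)F(x)$. We use $g(y)$ to transport the splitting to $y$ and to identify the split spaces. By Griffiths transversality, $g^{-1}dg$ increases depth by exactly one. So the depth one part $\gamma$ of $g$ satisfies
\begin{equation}\label{griffiths}
g^{-1}dg=d\gamma,\qquad d\gamma\wedge d\gamma=0 .
\end{equation}

A \emph{block} is a point of some $\cm_n$ with distinguished marked points, called \emph{probes}. Each probe comes with a M\"obius coordinate on its component, vanishing at the probe. Two blocks are glued at probes by $\zeta\zeta'=t^N$. For families $X,X'$ of split blocks, use the product splitting on the glued family. Then $g=(g_X\ot g_{X'})G(t)$ with $G(0)=1$, and
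\begin{equation}\label{cross}
\gamma=\gamma_X+\gamma_{X'}+\Gamma,\qquad\Gamma=\sum_{s\ge1}\Gamma_st^s,\qquad\partial_tG=G\,\partial_t\Gamma .
\end{equation}
We regard $\Gamma_s$ as a function with values in $\End V\ot\End V'$, zero on pairs of labels that do not match. Since depths are non-negative integers,
\begin{equation}\label{key}
\Gamma_s(T\ot T')\subseteq(T\ot D')\oplus(D\ot T').
\end{equation}
This is the point of Proposition \ref{parity}. For the Yang--Lee category, both depths can be $\frac12$.

\subsection{Tests and their operators}
A \emph{jet} $X$ is a family of blocks with one probe over a local Artin algebra, with a splitting at the closed point. A split block is a special case. Operators on $X$ have coefficients in the Artin algebra, so they form a finite-dimensional algebra $\End V_X$. Let $\fb(X)\subseteq(\End V_X)[t]$ be the graded algebra with the following generators:
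\begin{itemize}
\item in degree $0$, the depth and label projections;
\item in degree $s$, the contractions $(1\ot\Lambda)\Gamma_s$, for all jets $X'$ and all linear forms $\Lambda$ on $\End V_{X'}$.
\end{itemize}
We define a graded left $\fb(X)$-module $L(X)$ of maps $T\to V$, by induction on the degree and for all jets at once.
\begin{defn}
A \emph{test of spin $s\geq1$} is a jet $X'$ together with a linear form $\Lambda$ on the maps $T'\to D'$ that vanishes on the depth one part of $\fb_{s-s'}(X')L_{s'}(X')$ for every $s'<s$. Its \emph{operator} on a jet $X$ is
\[
O_\Lambda=(1\ot\Lambda)\Gamma_s:T\to T .
\]
The space $L_s(X)$ is spanned by these operators and by the spaces $\fb_{s-s'}(X)L_{s'}(X)$, $s'<s$.

For a block $x$, let $K_s(x)\subseteq T(x)$ be the common kernel of all operators of spin less than $s$. The vectors in $K_\infty=\bigcap_sK_s$ are called \emph{terminal}.
\end{defn}
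Extended by zero on the other depths, the tests of spin $s$ on $X'$ are exactly the linear forms on maps $T'\to D'$ that vanish on $L_s(X')$.
\begin{lemma}\label{ideal}
Let $v\in K_s(x)$ and let $X'$ be a jet. For $s'<s$ we have $\Gamma_{s'}(v\ot\cdot)\in V\ot L_{s'}(X')$. For $s'=s$, this holds for the $D\ot T'$ component.
\end{lemma}
\begin{proof}
We use \eqref{key}. For $s'<s$, every test of spin $s'$ kills the $T\ot D'$ component. Now let $s'\le s$ and $\ell\in D^*$. The form $\varphi\mapsto\ell(\varphi v)$ is a test of spin $s'$ on $x$, because $v\in K_{s'}$. Its operator is the $\ell$-coordinate of the $D\ot T'$ component.
\end{proof}
\begin{lemma}\label{natural}
\begin{enumerate}
\item The space $K_s(x)$, and the restriction to it of an operator of spin $s$, do not depend on the splitting.
\item If $x=x'\cup x''$ is nodal, with the probe on $x'$, then $O(x)=O(x')\ot1$ for a product splitting.
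\item Multiplying the coordinate by $\kappa>0$ multiplies an operator of spin $s$ by $\kappa^{-s/N}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (2) and (3) follow from \eqref{gluing} and \eqref{cross}. We prove (1) by induction on $s$. Let $v\in K_s$. By \eqref{cross} and Lemma \ref{ideal},
\[
G(v\ot\cdot)\equiv v\ot1+t^se\pmod{t^{s+1},\ V\ot L},
\]
where $e$ is the $T\ot D'$ component of $\Gamma_s(v\ot\cdot)$.

Another splitting is obtained by an automorphism $h$ of the filtration that is trivial on the associated graded. On $T\ot T'$ it replaces $G$ by $h^{-1}G(\pi h^{-1}G)^{-1}$, where $\pi$ is the projection onto $T\ot T'$. All these operators have coefficients in $\End V\ot\fb$, so they preserve $V\ot L$. Moreover $h$ fixes $v$ and $e$, and $\pi e=0$. So the congruence holds for the new splitting, with the same $e$. Tests of spin $s$ kill $L_s$, and (1) follows.
\end{proof}
From now on, an operator of spin $s$ is regarded as a partial map with domain $K_s$. Locally on $\cm_n$, including at the boundary, it is the restriction of a holomorphic matrix.

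\subsection{Commutation}
Let $x$ be a split block with probes $i\ne j$. Glue jets $X_1$ at $i$ and $X_2$ at $j$, with parameters $t$ and $t'$. Then
\[
\gamma=\gamma_{X_1}+\gamma_{X_2}+\Gamma^1(t)+\Gamma^2(t')+M,\qquad M=\sum_{s,s'\ge1}M_{ss'}t^st'^{s'} .
\]
Here $\Gamma^1+M$ is the cross-term between $X_1$ and the family $X_{02}$ obtained by gluing $x$ to $X_2$. The symmetric statement holds for $\Gamma^2+M$. In particular $M_{ss'}\in\fb_s(X_1)\ot\End V\ot\fb_{s'}(X_2)$. For the same reason, the coefficient of $t'^k$ in an element of $\fb(X_{02})$ lies in $\End V\ot\fb_k(X_2)$.
\begin{lemma}\label{mixed}
If $v$ lies in $K_s$ at $i$ and in $K_{s'}$ at $j$, then
\[
M_{ss'}(\cdot\ot v\ot\cdot)\in L_s(X_1)\ot V\ot\fb_{s'}(X_2)+\fb_s(X_1)\ot V\ot L_{s'}(X_2).
\]
\end{lemma}
\begin{proof}
We use induction on $s+s'$, for all jets at once. In each component of the left side, exactly one of the three blocks has depth $1$. By symmetry we may take a component in which $X_1$ has depth $0$.

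Let $\mu$ be a linear form on the last two factors that kills $V\ot L_{s'}(X_2)$. It suffices to show that contraction with $\mu$ gives an element of $L_s(X_1)$. This contraction is $O_\Lambda$, where $\Lambda$ is the following form on the jet $X_{02}$, truncated at order $s'$ in $t'$: evaluate at $v$, take the coefficient of $t'^{s'}$, and apply $\mu$. So we must show that $\Lambda$ is a test of spin $s$.

Let $O$ be the operator on $X_{02}$ of a test of spin $s''<s$. The constant term in $t'$ of $O(v\ot\cdot)$ vanishes, as $v\in K_s$. For $1\le k\le s'$, its coefficient of $t'^k$ is the contraction of $M_{s''k}(\cdot\ot v\ot\cdot)$ with that test. By induction it lies in $V\ot L_k(X_2)$. Multiplication by $\fb(X_{02})$ preserves $V\ot L(X_2)$. Hence $\Lambda$ kills $\fb(X_{02})O$, as required.
\end{proof}
\begin{proposition}\label{commute}
\begin{enumerate}
\item Let $O$ and $O'$ be operators, and let $v$ lie in the domains of $O_i$ and $O'_j$, with $i\neq j$. Then $O_iO'_jv$ and $O'_jO_iv$ are defined and equal.
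\item Let $v$ and $v'$ be terminal at probes with dual labels, and glue there. Then the flat section $v\ot v'$ lies in $T$ for all small $t$. It is terminal at every other probe at which $v$ is terminal.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $s,s'$ be the spins. By \eqref{griffiths}, $t\partial_t\gamma$ commutes with $t'\partial_{t'}\gamma$. Apply this identity to $v$, take the coefficient of $t^st'^{s'}$, and contract with the two tests.

A term vanishes if the factor applied first is a coefficient of $M$, by Lemma \ref{mixed}. It also vanishes if that factor is $\Gamma^1_a$ with $a<s$, or $\Gamma^2_a$ with $a<s'$, by Lemma \ref{ideal}. What remains is $ss'O_iO'_jv=ss'O'_jO_iv$, with the operators computed in the given splitting. Replacing $O$ by the operators of smaller spin shows that $O'_jv\in K_s$ at $i$. The other domain is treated in the same way.

(2) The module $L$ kills $v'$. So $\Gamma(v\ot v')=0$ by Lemma \ref{ideal}, and $G(v\ot v')=v\ot v'$. By Lemma \ref{mixed}, every Taylor coefficient of an operator at another terminal probe of $v$ kills $v\ot v'$.
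\end{proof}

\section{Existence of terminal vectors}\label{sec:term}
\subsection{Words}
For $m\geq2$ and $z\in\Conf_m(\C)$, consider the block with marked points $z_1,\dots,z_m,\infty$. Each $z_j$ is a probe, with the affine coordinate centered at $z_j$. We have $\dim T(z)\le C^m$, where $C=\sum_Xd_X$.

A \emph{word} $w$ is a finite composite of operators. It gives a partial linear map $w_j$ at each probe. By Proposition \ref{commute}, words at distinct probes commute and preserve each other's domains. A vector $v$ \emph{satisfies} a set $\ft$ of words at $j$ if $w_jv$ is defined and zero for all $w\in\ft$. We call $\ft$ \emph{realizable} if, for all $m$ and $z$, some non-zero $v\in T(z)$ satisfies $\ft$ at all probes.

We will use \emph{specialization}. Let $I$ be a set of at least two probes, and send the other points to $\infty$. A sequence of lines in $T(z)$ has a limit line in $T(z_I)\ot T(x'')$. Contraction with a suitable linear form on $T(x'')$ gives a non-zero vector of $T(z_I)$. By Lemma \ref{natural}(2), this preserves the conditions that words at probes of $I$ are defined, that they vanish, or that their values are linearly dependent.

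The set of $z$ at which such conditions have a non-zero solution is closed and analytic. Hence:
\begin{itemize}
\item[$(*)$] If $\ft$ is not realizable, there is $m_0$ such that, for every $m$ and general $z\in\Conf_m(\C)$, no non-zero vector satisfies $\ft$ at $m_0$ probes.
\end{itemize}

The empty set is realizable. Since $T(z)$ is finite-dimensional, Zorn's lemma gives a maximal realizable set $\ft$, which we fix. Call a word \emph{defined} if its domain contains every vector that satisfies $\ft$. A defined word is \emph{live} if it is not in $\ft$. By maximality, a word that kills all vectors satisfying $\ft$ belongs to $\ft$. The empty word is live. If $w$ is live, then $(*)$ applies to $\ft\cup\{w\}$.

\subsection{Two finiteness lemmas}
\begin{lemma}\label{chain}
Let $w_1,\dots,w_r,B_1,\dots,B_r$ be words. Suppose that each $B_aw_a$ is live, and that $B_aw_{a'}\in\ft$ for $a'>a$. Then $r\le2C$.
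\end{lemma}
\begin{proof}
Let $m_0$ satisfy $(*)$ for all the sets $\ft\cup\{B_aw_a\}$. Take $m$ large, $z$ general, and $v\ne0$ satisfying $\ft$ at all probes. Let $a$ be any function from the probes to $\{1,\dots,r\}$.

Apply the words $B_{a(j)}w_{a(j)}$ to $v$, one probe at a time. While at least $rm_0$ probes are unused, $(*)$ lets us choose the next probe so that the result is non-zero. So the product is non-zero over a set $I$ that omits at most $rm_0$ probes. One set $I$ serves for at least $r^m2^{-m}$ functions. These have at least $r^{m-rm_0}2^{-m}$ distinct restrictions to $I$.

The corresponding vectors $\prod_{j\in I}(w_{a(j)})_jv$ are linearly independent. Indeed, given a relation, let $a$ be its lexicographically least index. Apply the words $B_{a(j)}$ in order. At each stage the word is defined on all remaining terms, and at the end only the term $a$ survives. Thus $r^{m-rm_0}2^{-m}\le C^m$ for all large $m$.
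\end{proof}
\begin{lemma}\label{nil}
Let $B$ be a non-empty word, and suppose that $B^kw$ is defined for all $k\ge0$. Then $B^Ew\in\ft$, where $E=C^2$.
\end{lemma}
\begin{proof}
\emph{Step 1. For all $m$ and $z$, there is $v\ne0$ satisfying $\ft$ at all probes such that, for each $j$, the minimal polynomial of $B_j$ on $w_jv$ has degree at most $E$.}

Start with $2m$ probes. Suppose $v\neq0$ satisfies $\ft$ on a set $I$. Let $n(v,I)$ be the dimension of the span of the vectors $\prod_{j\in I}(c_j)_jv$, where each $c_j$ is empty or of the form $B^kw$. Initially $n(v,I)\le E^m$.

Suppose that for some $j\in I$ the minimal polynomial $q=\prod(y-\lambda)^{e_\lambda}$ has degree $e>E$. Put $v_\lambda=\frac{q}{y-\lambda}(B_j)w_jv$. This vector is non-zero and satisfies $\ft$ on $I\setminus j$. Consider the span of the vectors above with $c_j$ non-empty, or rather of the form $B^kw$. It is a $\C[B_j]$-module killed by $q$. Its number of Jordan blocks of eigenvalue $\lambda$ and size $e_\lambda$ is $n(v_\lambda,I\setminus j)$. So $n(v_\lambda,I\setminus j)\le n(v,I)/e$ for some $\lambda$.

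Replace $(v,I)$ by $(v_\lambda,I\setminus j)$ and repeat. This can happen at most $m$ times, so the condition holds on at least $m$ probes. It is a closed analytic condition. Hence one set of $m$ probes serves for all configurations, and we specialize to it.

\emph{Step 2. The roots can be made zero.}

The partial map $B_j$ has finitely many eigenvalues on each block. Let $\Xi(z)$ be the set of tuples $(q_1,\dots,q_m)$ of monic polynomials of degree $E$ such that:
\begin{itemize}
\item the roots of $q_j$ are eigenvalues of $B_j$ or zero;
\item some $v\neq0$ satisfies $\ft$ and $q_j(B_j)w_jv=0$ for all $j$.
\end{itemize}
By Step 1 this finite set is non-empty. Outside a proper analytic subset of $\Conf_m(\C)$, the sets $\Xi(z)$ form a finite analytic covering.

Fix $j$, and use the coordinates $u_i=1/(z_i-z_j)$, $i\ne j$. Let $s>0$ be the total spin of $B$. By Lemma \ref{natural}(3) and compactness of $\cm_{m+1}$, the eigenvalues are homogeneous of degree $s/N$ and are $O(|u|^{s/N})$. For a polynomial $\psi$ with $\psi(0)=0$, let $F_j(u)$ be the average over $\Xi(z)$ of $\sum_{q_j(\lambda)=0}\psi(\lambda)$. By Riemann's extension theorem, $F_j$ is a symmetric polynomial on $\C^{m-1}$. It vanishes at $0$, and its degree is at most $s\deg\psi$.

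Now fix $k\geq2$ and $\zeta\in\Conf_k(\C)$, and let $j\le k$. Consider the points $u$ whose coordinates are $0$ or one of the $k-1$ numbers $1/(\zeta_i-\zeta_j)$. By Lemma \ref{natural}(2), a limit of roots at such a point is zero or an eigenvalue of $B_j$ on a sub-configuration of $\zeta$. So all these limits, for all $j\leq k$, lie in a finite set $\Sigma$ that does not depend on $m$. Choose $\psi$ equal to $1$ on $\Sigma\setminus\{0\}$. Then $0\le F_j\le E$ at these points.

The value of $F_j$ there is a polynomial $f_j$ in the multiplicities $n_1,\dots,n_{k-1}$ of the non-zero coordinates. Its degree is bounded independently of $m$, it is bounded by $E$ on the lattice simplex $\sum n_i\le m-1$, and $f_j(0)=0$. So the coefficients of $f_j(m\,\cdot)$ are bounded, and $f_j(1,\dots,1)=O(1/m)$.

For large $m$ we get $\sum_{j\le k}f_j(1,\dots,1)<1$. Let general configurations tend to $(\zeta,\infty,\dots,\infty)$. Along a subsequence there are tuples in $\Xi(z)$ for which all roots of $q_1,\dots,q_k$ tend to $0$. By specialization, a non-zero vector of $T(\zeta)$ satisfies $\ft\cup\{B^Ew\}$ at all probes. So this set is realizable, and $B^Ew\in\ft$.
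\end{proof}
\begin{proposition}\label{terminal}
For all $m$ and $z$, some non-zero vector of $T(z)$ is terminal at all probes.
\end{proposition}
\begin{proof}
Call a set $\cu$ of live words \emph{essential} if, for every non-empty set $\mathcal S$ of live words, there is a word $c$ with $c\mathcal S\subseteq\cu\cup\ft$ and $c\mathcal S\not\subseteq\ft$. The set of all live words is essential, and an essential set is non-empty.

Let $\cu$ be essential. Suppose that $O$ is an operator such that $Ow$ is defined for all $w\in\cu$ and live for some. Choose $c$ for the set of live words $Ow$, and put $B=cO$. Then $B\cu\subseteq\cu\cup\ft$ and $B\cu\not\subseteq\ft$. By Lemma \ref{nil}, $B^E\cu\subseteq\ft$. So the proper subset $\cu'=\{w\in\cu:Bw\in\ft\}$ is again essential: given $\mathcal S$, first move it into $\cu\cup\ft$, and then apply the largest power of $B$ that leaves a live word.

By Lemma \ref{chain}, this shrinking stops after at most $2C$ steps. For the final set $\cu$, induction on the spin shows that $Ow\in\ft$ for every operator $O$ and every $w\in\cu$.

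Fix $w\in\cu$. Start from a vector satisfying $\ft$ at all probes. By $(*)$, for general $z$ we can apply $w$ at all but $m_0$ probes and keep the vector non-zero. The result is terminal at those probes. Specialization finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{unitary}}
Assume $\alpha>0$. By Proposition \ref{terminal}, the pigeonhole principle and specialization, there is a label $b$ with the following property. For each $k\ge2$ there is a non-zero terminal vector $v_k\in T(z_1,\dots,z_k)$ whose probes all have label $b$. By Proposition \ref{parity}(2), $\rho v_2$ is terminal, and its probes have label $a=b^*$.

Glue a copy of $\rho v_2$, by its first probe, to each probe of $v_k$. In the $j$-th copy, the point $\infty$ goes to $z_j$, and the second probe goes to a freely varying point near $z_j$. By Proposition \ref{commute}(2), the resulting flat section lies in $T$ on an open subset of the configuration space of these $k$ points. Hence all its analytic continuations lie in $T$. Now let the $k$ points collide. We find that for some $c$, the part of $T$ in $\Hom(c,a^{\ot k})$ contains a non-zero local subsystem.

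Let $W_k(c)$ be the largest such subsystem. Put $W_k=\bigoplus_cW_k(c)\ot c\subseteq a^{\ot k}$ and $W_1=a$. Each $W_k$ is non-zero and stable under braids. Restriction to the boundary gives $W_k\subseteq W_i\ot W_{k-i}$. A point labelled $\un$ forces depth at least $\alpha$, so $\Hom(\un,W_k)=0$. Therefore
\[
R=\un\oplus\bigoplus_{k\ge1}\big(W_k^*\bx\overline W_k^*\big)_{B_k}
\]
is a commutative algebra in $\mathrm{Ind}(\ce\bx\overline\ce)$, generated in degree $1$, with $R^0=\C$. A polarization is definite on $T$, so it gives a non-zero braid-invariant form on $W_k(c)$. Hence $R_k\ne0$ for all $k$. This contradicts Proposition \ref{hilbert}.

Thus $\alpha\le0$. The same argument for $\ce^{rev}$ shows that all degrees are non-negative. So $p=0$, and the polarizations are definite. \qed

\section{Integrality and the main theorem}\label{sec:int}
\subsection{Spectral one-forms}
We use the following result of Gromov--Schoen, Zuo and Eyssidieux. See \cite{GS,Zuo}, \cite[\S3.3]{Ey}, and the account in \cite{BBT}.
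\begin{theorem}\label{harmonic}
Let $V$ be a semisimple local system of rank $r$, over a $p$-adic field, on a smooth projective variety. The differential of an equivariant pluriharmonic map to the extended building of $GL_r$ defines a multivalued holomorphic one-form $\{\eta_1,\dots,\eta_r\}$. Its power sums are holomorphic symmetric differentials. It depends only on $V$, and it is compatible with direct sums and with pull-backs that remain semisimple. It vanishes if and only if the monodromy is bounded.
\end{theorem}
The theorem applies to the stacks $\cm_n$, by passing to a smooth projective cover and descending.

\subsection{Proof of Theorem \ref{integral}}
The category $\ce$ is defined over a number field $K$ \cite[Theorem 2.31]{ENO1}. Fix a finite place of $K$. We show that all the forms $\eta$ vanish.

Take marked points $\infty,z_1,\dots,z_m$ with labels $a_0,\dots,a_m$. The vector field $\xi=\sum z_i^2\partial_{z_i}$ corresponds to moving the point $\infty$, and it is logarithmic along the boundary. For $k\ge1$ put
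\[
f_m(z)=\sum_{a_0,\dots,a_m}\ \prod_{i=1}^m\frac{d_{a_i}}{\dim\ce}\ \sum_\eta\eta(\xi)^k ,
\]
where $\eta$ runs over the forms of $V(a_0,\dots,a_m)$. This function is locally bounded on $\C^m$. So it is a symmetric polynomial, which is translation-invariant and homogeneous of degree $k$.

On the divisor $z_1=z_2$, the local system is a sum of pull-backs of $V(a_0,b,a_3,\dots,a_m)$, up to finite characters. The forms are holomorphic, so they kill the logarithmic normal direction. Since $\sum_{a,a'}d_ad_{a'}N_{aa'}^b=d_b\dim\ce$, the restriction of $f_m$ to $z_1=z_2$ is $f_{m-1}$.

Fix $\zeta\in\Conf_r(\C)$ with $r\geq2$, and let $m$ be large. The value of $f_m$ at the point where $\zeta_i$ is repeated $n_i$ times is a polynomial in $(n_i)$ of degree at most $k$. It equals $f_r(\zeta)$ whenever all $n_i\ge1$, so it is constant. It vanishes at $(m,0,\dots,0)$. Thus $f_r=0$ for every $k$.

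The weights in $f_r$ are positive, so every $\eta(\xi)$ is zero. Any marked point can play the role of $\infty$, so every $\eta$ is zero. The pure braid group representations are therefore bounded at each finite place. The same holds for groups that contain them with finite index, and the traces are algebraic integers. \qed

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{reduction}, it suffices to show that no critical category $\ce$ exists. Theorem \ref{unitary} applies to all Galois conjugates of $\ce$. With Theorem \ref{integral}, it shows that the traces of $\mathsf B_n$ on $V_n$ are integers of $K$ with all conjugates bounded. So there are finitely many traces. The representation is semisimple, so its image $G_n$ is finite.

Let $Z_n$ be the trace of a uniformly random element of $G_n$. Then $\mathbb E(Z_n^k\overline Z_n^{\,l})$ is the dimension in Theorem \ref{moments}. For large $n$ and every embedding $\sigma$ of $K$,
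\[
1\le\mathbb E|\sigma Z_n|^2=\mathbb E|Z_n|^2\le c .
\]
The ring of integers $\mathcal O_K$ is a lattice in $K\ot\mathbb R$, so the laws of the $Z_n$ are tight on the discrete set $\mathcal O_K$. A subsequence converges to a law $\mu$ on $\mathcal O_K$. All moments converge too, because the higher moments are bounded.

The mixed moments of $\mu$ vanish for $k\ne l$, and they are at most $k!\,c^k$ for $k=l$. So the characteristic function of $\mu$, viewed as a law on $\C$, is the sum of its Taylor series and is radial. Hence $\mu$ is invariant under rotations. As $\mu$ has countable support, it is concentrated at $0$. But its second moment is at least $1$. This contradiction proves the theorem. \qed

\section{Applications}\label{sec:app}
\subsection{Proof of Corollary \ref{cor:simple}}
Statement \ref{st1} is a special case of Theorem \ref{main}. A non-pointed simple integral modular category would be critical, which gives Statement \ref{st2}. The last assertion follows from the description of simple weakly group-theoretical categories in \cite[Proposition 9.11]{ENO2}. \qed

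\subsection{Proof of Corollary \ref{cor:perfect}}
A non-trivial perfect modular category $\cc$ satisfies $\cc_{ad}=\cc$, so it is not nilpotent. By Proposition \ref{reduction}, it contains a non-trivial Tannakian subcategory. A minimal one is $\Rep(G)$ with $G$ simple, and $G$ is non-abelian because $\cc$ is perfect. Then $|G|^2$ divides $\fp(\cc)$ \cite[\S4.4]{DGNO}. We have $|G|\ge60$, and $|G|$ is even by the Feit--Thompson theorem. \qed

\medskip
The bound is attained by the center of $\Rep(A_5)$, as observed in \cite{BP}. So $3600$ is also the least dimension of a non-trivial perfect factorizable semisimple Hopf algebra. The companion question of \cite{BP}, whether the least rank is $22$, is not decided here.

\subsection{Proof of Corollary \ref{cor:more}}
The three properties are known for weakly group-theoretical categories, by \cite{GHR}, \cite[Theorem 1.5]{ENO2} and \cite{GN} respectively. Now apply Theorem \ref{main}. \qed

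\end{document}
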